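\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{lmodern,amssymb,amsthm,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\i}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}

\title{\Large\bf On the two-point function of critical bond percolation\\ on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bond percolation on the square lattice is considered on its critical line. A closed formula is obtained for the probability that two vertices belong to the same cluster, for every relative position of the vertices. It is a finite sum of determinants with trigonometric entries. More generally, the full distribution of the number of loops that separate two points is computed. The proof rests on an overlap of two polynomial solutions of the quantum Knizhnik-Zamolodchikov equations. Along the diagonal, the probabilities are shown to be dyadic rationals with an explicit denominator.
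\end{abstract}

\tableofcontents

\section{Introduction and results}

Few lattice models have correlation functions that are known exactly at every finite distance. For the planar Ising model, they are determinants whose size grows with the distance \cite{KO,MPW}, and explicit local formulas exist for dimers \cite{Kenyon}. Both models are free-fermionic. Critical bond percolation on the square lattice is integrable \cite{BKW}, but it is not free, and much less is known about its correlations on the lattice.

The subject of this article is the most basic of them. We declare each horizontal edge of $\mathbb Z^2$ open with probability $p\in(0,1)$, and each vertical edge with probability $1-p$, independently. This model is critical, and almost surely all of its clusters and dual clusters are finite \cite[Section 11.9]{Grimmett}. Its \textit{two-point function} is
\begin{equation}
  \tau_p(x)=\mathbb P_p(0\text{ and }x\text{ are joined by an open path}),\qquad x\in\mathbb Z^2 .
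\end{equation}

Duality gives $\tau_{1/2}(1,0)=3/4$. Mitra and Nienhuis conjectured several connection probabilities from data on cylinders \cite{MN}. One of them implies $\tau_{1/2}(1,1)=11/16$, which simulations support \cite{HBZD}. To our knowledge, no formula for general $x$ has been proposed. The exact probabilities derived from integrability mostly concern events at a boundary, such as the passage of a hull \cite{IP,Zhou} or the link pattern of a half-plane \cite{Romik,ABC}.

The closest earlier results belong to the XXZ spin chain at $\Delta=-\frac12$. Starting from Bethe-ansatz multiple integrals, Kitanine, Maillet, Slavnov and Terras wrote the generating function of the magnetisation of an interval as a sum of determinants \cite{KMST}. Our formula has the same shape, and theirs served as our guide. Their observable is, however, a different one. In the loop language, it gives weights $2\cos(\frac\pi3\pm\eta)$ to the loops around the two end points, whereas $\tau_p$ requires both weights to vanish. Cantini computed emptiness formation probabilities of the finite chain \cite{Cantini}, one of which corresponds to a single term of our sum.

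\subsubsection{The loop model}

The interfaces between the clusters and the dual clusters form loops on the medial lattice. Each face of this lattice contains either a vertex of $\mathbb Z^2$ or a dual vertex. We label the faces by pairs of integers, so that the vertex $(a,b)$ lies in the face $(a-b,a+b)$. In these coordinates, each medial vertex joins its south-west and north-east faces with probability $p$, and its other two faces with probability $1-p$.

For $r,s\geqslant0$, let $\mathcal N$ be the number of loops that separate the faces $(0,0)$ and $(r,s)$, and define
\begin{equation}
  \mathcal G_{r,s}(w)=\mathbb E_p\big[w^{\mathcal N}\big].
\end{equation}
Two vertices lie in the same cluster exactly when no loop separates them. Hence,
\begin{equation}
  \label{eqn:Tau}
  \tau_p(a,b)=\mathcal G_{a-b,a+b}(0),\qquad a\geqslant|b|.
\end{equation}
The remaining positions follow from $\tau_p(-x)=\tau_p(x)$ and $\tau_p(b,a)=\tau_{1-p}(a,b)$.

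\subsubsection{The exact formula}

We parameterise
\begin{equation}
  p=\frac{\sin\lambda}{\sin(\pi/3+\lambda)},\quad 0<\lambda<\frac\pi3,\qquad w=2\cos\theta,
\end{equation}
so that $p=\frac12$ corresponds to $\lambda=\frac\pi6$. We need two functions,
\begin{equation}
  \kappa(u)=\frac{3\cos(u/2)}{1+2\cos u},\qquad \gamma(u)=1-\frac{3}{4\sin^2u}.
\end{equation}
For variables $u_1,\dots,u_m$ and signs $\epsilon\in\{\pm1\}^m$, we set
\begin{equation}
  \label{eqn:DefC}
  v_c=u_c-\frac{\pi}{6}\epsilon_c,\qquad
  C_\epsilon=\prod_{c<d}\gamma(v_c-v_d)\prod_{\substack{c<d\\ \epsilon_c\neq\epsilon_d}}\gamma(u_c-u_d).
\end{equation}
The sum
\begin{equation}
  \label{eqn:DefF}
  F_m(u_1,\dots,u_m)=\sum_{\epsilon\in\{\pm1\}^m}\ee^{\i\theta(\epsilon_1+\dots+\epsilon_m)}\,C_\epsilon\,\det_{c,d=1}^m\kappa(v_c-v_d)
\end{equation}
is a symmetric function that depends only on the differences of its arguments. Our main result is the following.

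\begin{theorem}
\label{thm:Main}
Let $r,s\geqslant0$ and $m=r+s\geqslant1$. The function $F_m$ is holomorphic at the point with $r$ coordinates equal to $\lambda$ and $s$ coordinates equal to $0$, and
\begin{equation}
  \mathcal G_{r,s}(w)=F_m(\underbrace{\lambda,\dots,\lambda}_{r},\underbrace{0,\dots,0}_{s}).
\end{equation}
In particular, the choice $\theta=\pi/2$ gives the two-point function \eqref{eqn:Tau}.
\end{theorem}

The individual terms of \eqref{eqn:DefF} may be singular at this point. We give a term-by-term version as a multiple residue in Section \ref{sec:Homogeneous}. For $m=2$, the theorem yields
\begin{equation}
  \tau_p(1,0)=\frac{3(5+6\cos\lambda)}{8(1+\cos\lambda)(1+2\cos\lambda)},\qquad \tau_p(1,1)=\frac{11}{16},
\end{equation}
in agreement with the two values quoted above.

We follow the strategy with which Hagendorf and Parez computed the bipartite fidelity of an open XXZ chain \cite{HP}. We embed the quantity of interest in an overlap of solutions to the quantum Knizhnik-Zamolodchikov equations, with two groups of spectral parameters. A factorised component, reduction relations and a degree bound express this overlap through characters. The asymptotics of the characters then give the result for the plane.

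\subsubsection{The diagonal}

For $r=0$, all arguments of $F_m$ coincide. Thus $\mathcal G_{0,m}$, and with it $\tau_p(a,a)$, does not depend on $p$. Our second result describes the arithmetic of this case.

\begin{theorem}
\label{thm:Diagonal}
For each $m\geqslant1$, the polynomial $2^{m^2}\mathcal G_{0,m}(w)$ has integer coefficients. In particular, $2^{4a^2}\tau_p(a,a)$ is an integer. The coefficient of $w^m$ is
\begin{equation}
  \label{eqn:Pascal}
  \det_{i,j=0}^{m-1}\left(\delta_{ij}+\binom{i+j}{i}\right)=2,\,5,\,20,\,132,\dots
\end{equation}
\end{theorem}

The determinant \eqref{eqn:Pascal} counts the cyclically-symmetric plane partitions in a cube of size $m$ \cite{Andrews}. For this leading coefficient, see also the conjecture in \cite[Section 7]{MN} and the finite-size results of \cite{Cantini}. The same denominators $2^{m^2}$ appear in the spin-chain data of \cite{KMST}.

\subsubsection{Outline}

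In Section \ref{sec:Overlap}, we introduce the overlap and compute it in finite size. In Section \ref{sec:Limit}, we identify it with an expectation value on a cylinder, let the circumference tend to infinity, and prove Theorem \ref{thm:Main}. Section \ref{sec:Homogeneous} treats coinciding parameters and contains the proof of Theorem \ref{thm:Diagonal}. We close with some open problems in Section \ref{sec:Conclusion}.

\section{An overlap for a solution of the quantum Knizhnik-Zamolodchikov equations}
\label{sec:Overlap}

Here we work with generic spectral parameters. Section \ref{sec:Notations} collects the known facts that we use. In Section \ref{sec:Expansion}, we define the overlap and expand it in factorised terms. In Section \ref{sec:Characters}, we evaluate the resulting sums.

\subsection{Notations}
\label{sec:Notations}

We abbreviate $[u]=\sin(\pi/3+u)$ and note that
\begin{equation}
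  \label{eqn:Trig}
  [u]=[-u]+\sin u,\qquad 4[u][-u]\sin u=\sin3u,\qquad
  \gamma(u)=-\frac{[u][-u]}{\sin^2u},\qquad \kappa(u)=\frac{3\cos(3u/2)}{4[u][-u]}.
\end{equation}

\subsubsection{Link patterns and the polynomial solution}

Let $L=2n$. A link pattern is a non-crossing pairing of the sites $1,\dots,L$. The Temperley-Lieb generator $e_i$ pairs the sites $i,i+1$ with each other and joins their former partners. Closed loops have weight $1$. The matrix
\begin{equation}
  \check R_i(u)=\frac{[-u]+\sin u\;e_i}{[u]}
\end{equation}
satisfies the braid Yang-Baxter equation and $\check R_i(u)\check R_i(-u)=1$.

We use the following results of Di Francesco and Zinn-Justin \cite{DFZJ}, rewritten in additive variables. There is a vector $\Psi(u)=\Psi(u_1,\dots,u_L)$, whose components $\Psi_\pi$ are trigonometric polynomials labelled by link patterns, with these properties.
\begin{itemize}
\item It obeys the exchange relations
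\begin{equation}
  \label{eqn:Exchange}
  \check R_i(u_i-u_{i+1})\Psi(\dots,u_i,u_{i+1},\dots)=\Psi(\dots,u_{i+1},u_i,\dots).
\end{equation}
Its components are unchanged if the pattern and the parameters are rotated together.
\item The component of the fully nested pattern, which pairs $i$ with $L+1-i$, is
\begin{equation}
  \label{eqn:Nested}
  \prod_{1\leqslant i<j\leqslant n}[u_i-u_j]\prod_{n<i<j\leqslant L}[u_i-u_j].
\end{equation}
\item The sum of the components is
\begin{equation}
  \label{eqn:DefZ}
  Z_L(u)=c_L\frac{\det_{j,k=1}^L\ee^{\i\mu_ju_k}}{\prod_{j<k}\sin(u_j-u_k)},\qquad
  \{\mu_1,\dots,\mu_L\}=\{3j\pm1: j=1-n,3-n,\dots,n-1\},
\end{equation}
with a constant $c_L\neq0$. Up to a monomial, this is the Schur function of the partition $(n-1,n-1,\dots,1,1,0,0)$ in the variables $z_j=\ee^{2\i u_j}$. We call it the character.
\item We have $Z_0=Z_2=1$ and the reduction relation
\begin{equation}
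  \label{eqn:Reduction}
  Z_L\big(u_1,\dots,u_{L-2},t,t+\tfrac\pi3\big)=\prod_{j=1}^{L-2}[u_j-t]\;Z_{L-2}(u_1,\dots,u_{L-2}).
\end{equation}
\end{itemize}
By \eqref{eqn:DefZ}, the character is symmetric and satisfies $Z_L(-u)=Z_L(u)$. Moreover, $\ee^{\i(n-1)u_1}Z_L$ is a polynomial of degree $n-1$ in $z_1$.

\subsubsection{Spin components}

Let $\zeta=\ee^{\i\pi/6}$. We map a link pattern to $(\mathbb C^2)^{\otimes L}$ by placing $\zeta|\up\dn\rangle+\zeta^{-1}|\dn\up\rangle$ on each pair $i<j$. Under this standard map \cite{BKW}, $\check R_i(u)$ becomes a symmetric matrix that conserves the number of up spins. It acts by a scalar on $|\up\up\rangle$ and $|\dn\dn\rangle$, and
\begin{equation}
  \label{eqn:Swap}
  \langle\up\dn|\check R(u)|\dn\up\rangle=\langle\dn\up|\check R(u)|\up\dn\rangle=\frac{\sin u}{[u]}.
\end{equation}
Co-vectors are obtained by transposition. We write $|\Psi(u)\rangle$ for the image of $\Psi(u)$. It obeys \eqref{eqn:Exchange}, and its component along $\up^n\dn^n$ is $\zeta^n$ times \eqref{eqn:Nested}, since only the nested pattern contributes. With $\up=+1$ and $\dn=-1$, the rotation property reads
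\begin{equation}
  \label{eqn:Rotation}
  \Psi_{\sigma_1\cdots\sigma_L}(u_1,\dots,u_L)=\zeta^{-2\sigma_L}\,\Psi_{\sigma_L\sigma_1\cdots\sigma_{L-1}}(u_L,u_1,\dots,u_{L-1}).
\end{equation}

\subsection{The overlap}
\label{sec:Expansion}

Fix $0\leqslant m\leqslant L$ and split the sites into $X=\{1,\dots,m\}$ and $Y=\{m+1,\dots,L\}$. Draw a pattern $\pi$ below the sites and a pattern $\pi'$ above them. Let $\mathcal N(\pi,\pi')$ be the number of resulting loops that visit $X$ an odd number of times. We define
\begin{equation}
  \Omega_{m,L}(u)=\sum_{\pi,\pi'}\Psi_\pi(u)\Psi_{\pi'}(-u)\,w^{\mathcal N(\pi,\pi')}.
\end{equation}
In particular, $\Omega_{0,L}=Z_L^2$. In terms of spins,
\begin{equation}
  \label{eqn:SpinOverlap}
  \Omega_{m,L}(u)=\langle\Psi(-u)|\,\ee^{\i(\theta-\pi/3)(\sigma_1^z+\dots+\sigma_m^z)}\,|\Psi(u)\rangle .
\end{equation}
Indeed, the right-hand side sums over the orientations of the loops. A clockwise loop has the weight $\zeta^2=\ee^{\i\pi/3}$. Its total spin on $X$ is $1$ if it visits $X$ an odd number of times, and $0$ otherwise. Adding the opposite orientation gives $2\cos\theta$ in the first case and $1$ in the second.

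To expand \eqref{eqn:SpinOverlap}, we use a resolution of the identity familiar from the $F$-basis of \cite{MS}. Consider $k+l$ consecutive sites. If $A$ is a set of $k$ of them and $B$ its complement, let $(A,B)$ be the ordering that lists first $A$ and then $B$, each increasingly. Let $\check R_{(A,B)}$ be the product of $\check R$-matrices that brings the parameters into this order through \eqref{eqn:Exchange}. By the Yang-Baxter equation, it does not depend on the transpositions used.

\begin{lemma}
\label{lem:Resolution}
On the subspace with $k$ up spins and $l$ down spins, we have
\begin{equation}
  1=\sum_{|A|=k}\ \prod_{a\in A,\,b\in B}\frac{[u_b-u_a]}{\sin(u_b-u_a)}\;\check R_{(B,A)}^{-1}|\dn^l\up^k\rangle\langle\up^k\dn^l|\check R_{(A,B)} .
\end{equation}
The same holds with the roles of $\up$ and $\dn$ exchanged.
\end{lemma}
\begin{proof}
The number of terms equals the dimension of the subspace. It therefore suffices to compute
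\[
  \langle\up^k\dn^l|\check R_{(A,B)}\check R_{(B',A')}^{-1}|\dn^l\up^k\rangle .
\]
The operator in the middle takes the order $(B',A')$ to $(A,B)$. Reordering inside a block of equal spins changes the matrix element only by a non-zero factor.

If $A\neq A'$, we may put an element of $A\cap B'$ first in both orders. The operator then acts trivially on the first site, whose spins in the vector and the co-vector differ. Hence, the matrix element is zero.

If $A=A'$, the operator is a product of $kl$ matrices $\check R(u_b-u_a)$. Each of them has to exchange two spins, and so \eqref{eqn:Swap} gives $\prod_{a,b}\sin(u_b-u_a)/[u_b-u_a]$.
\end{proof}

For a set $I$ of $n$ sites with complement $J$, we define
\begin{align}
  \varpi_I&=\prod_{\substack{i,i'\in I\\ i\neq i'}}[u_i-u_{i'}]\prod_{\substack{j,j'\in J\\ j\neq j'}}[u_j-u_{j'}]\prod_{i\in I,\,j\in J}\frac{[u_i-u_j]}{\sin(u_i-u_j)},\\
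  \Lambda_I(\alpha,\beta)&=(-1)^n\prod_{i\in I}\sin(\alpha-u_i)\prod_{j\in J}\sin(\beta-u_j).
\end{align}

\begin{proposition}
\label{prop:Expansion}
With $v_c$ as in \eqref{eqn:DefC}, we have
\begin{equation}
  \label{eqn:Expansion}
  \Omega_{m,L}=\sum_{\epsilon\in\{\pm1\}^m}\ee^{\i\theta(\epsilon_1+\dots+\epsilon_m)}\prod_{\substack{c<d\\ \epsilon_c\neq\epsilon_d}}\gamma(u_c-u_d)\sum_{|I|=n}\varpi_I\prod_{c=1}^m\frac{\Lambda_I(v_c-\frac\pi6,v_c+\frac\pi6)}{\prod_{j=1}^L\cos(v_c-u_j)} .
\end{equation}
In particular, $\sum_I\varpi_I=Z_L^2$.
\end{proposition}
\begin{proof}
We first expand the overlap in factorised terms, and then match them with \eqref{eqn:Expansion}.

\medskip\noindent\textit{Step 1:} We insert Lemma \ref{lem:Resolution} into \eqref{eqn:SpinOverlap} on $X$, and its version with exchanged spins on $Y$. This produces a sum over splittings $X=X_+\sqcup X_-$ and $Y=Y_+\sqcup Y_-$, where $I=X_+\cup Y_+$ has $n$ elements and carries the up spins. Set $k=|X_+|$ and $l=|X_-|$.

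By the exchange relations, $|\Psi(u)\rangle$ contributes its component for the order $(X_+,X_-,Y_-,Y_+)$. Since $\check R(-u)^t=\check R(u)^{-1}$, the co-vector $\langle\Psi(-u)|$ contributes its component for the order $(X_-,X_+,Y_+,Y_-)$. In both, the up spins are cyclically consecutive. We use \eqref{eqn:Rotation} to pass to the orders $(Y_+,X_+,X_-,Y_-)$ and $(X_+,Y_+,Y_-,X_-)$, where \eqref{eqn:Nested} applies. The resulting phases are $\zeta^{2k-n}$ and $\zeta^{n-2l}$. Together with $\ee^{\i(\theta-\pi/3)(k-l)}$, they give $\ee^{\i\theta(k-l)}$.

The rest of the term is a product over pairs of sites. Write $x_\pm,y_\pm$ for parameters of sites in $X_\pm,Y_\pm$. Two sites $i,j$ of the same block contribute $[u_i-u_j][u_j-u_i]$. The other pairs contribute
\begin{equation}
  \label{eqn:Pairs}
  [y_+-x_+]^2,\qquad[x_--y_-]^2,\qquad\frac{[y_+-y_-]}{\sin(y_+-y_-)},\qquad\frac{[x_--x_+]}{\sin(x_--x_+)},
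\end{equation}
except for the pairs $(x_+,y_-)$ and $(x_-,y_+)$, which contribute $1$.

\medskip\noindent\textit{Step 2:} The $c$-th factor of the last product in \eqref{eqn:Expansion} equals
\begin{equation}
  \prod_{i\in I}\frac{[u_i-u_c]}{[u_c-u_i]}\prod_{j\in J}\frac{\sin(u_c-u_j)}{[u_c-u_j]}\quad\text{if }\epsilon_c=1,\qquad
  \prod_{i\in I}\frac{\sin(u_i-u_c)}{[u_i-u_c]}\prod_{j\in J}\frac{[u_c-u_j]}{[u_j-u_c]}\quad\text{if }\epsilon_c=-1.
\end{equation}
The first expression vanishes if $c\in J$, and the second if $c\in I$. Hence, only the terms with $I\cap X=\{c:\epsilon_c=1\}$ survive. Collecting their factors pair by pair reproduces Step 1. The only pairs that involve $\gamma$ are the pairs $(x_+,x_-)$. With $u=x_+-x_-$, they give
\[
  \gamma(u)\,\frac{[u]}{\sin u}\,\frac{\sin^2u}{[u]^2}=\frac{[-u]}{\sin(-u)},
\]
as required by \eqref{eqn:Pairs}. The last claim of the proposition is the case $m=0$.
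\end{proof}

\subsection{Characters and determinants}
\label{sec:Characters}

The sum over $I$ with a single factor $\Lambda_I$ is a product of two characters. We show this by the induction on reduction relations and degrees used in \cite{HP}.

\begin{proposition}
\label{prop:TwoCharacters}
We have
\begin{equation}
  \label{eqn:TwoCharacters}
  \sum_{|I|=n}\varpi_I\Lambda_I(\alpha,\beta)=Z_L(u)\,Z_{L+2}\big(u,\alpha+\tfrac\pi3,\beta-\tfrac\pi3\big).
\end{equation}
\end{proposition}
\begin{proof}
Both sides equal $1$ for $L=0$. Let $L\geqslant2$. The left-hand side is symmetric in $u_1,\dots,u_L$ and changes sign under $u_1\to u_1+\pi$. Its possible poles at $z_i=z_j$ are simple, and so they are absent by symmetry. Each of its terms is $O(\ee^{(L-1)|\mathrm{Im}\,u_1|})$ as $u_1\to\pm\i\infty$. Hence, after multiplication by $\ee^{\i(L-1)u_1}$, it is a polynomial in $z_1$ of degree at most $L-1$. The same is true of the right-hand side.

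Now set $u_{L-1}=t$ and $u_L=t+\frac\pi3$. Since $[-\frac\pi3]=0$, only the sets with $L\in I$ and $L-1\in J$ contribute. Every other site $j$ interacts with these two sites through the factor $[u_j-t]^2$, whether it lies in $I$ or in $J$. The left-hand side therefore reduces to its version for $L-2$ sites, multiplied by
\begin{equation}
  -\sin\big(\alpha-t-\tfrac\pi3\big)\sin(\beta-t)\prod_{j=1}^{L-2}[u_j-t]^2
  =\big[\alpha+\tfrac\pi3-t\big]\big[\beta-\tfrac\pi3-t\big]\prod_{j=1}^{L-2}[u_j-t]^2 .
\end{equation}
By \eqref{eqn:Reduction}, the right-hand side reduces with the same factor. By induction and symmetry, the two sides agree at $u_1=u_j\pm\frac\pi3$ for $2\leqslant j\leqslant L$. These are $2(L-1)\geqslant L$ distinct values of $z_1$, which proves \eqref{eqn:TwoCharacters}.
\end{proof}

Sums with several factors $\Lambda_I$ obey a Wick formula, of the kind known for ratios of characteristic polynomials \cite{BOS}. We write $\langle f_I\rangle=Z_L^{-2}\sum_I\varpi_If_I$.

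\begin{lemma}
\label{lem:Wick}
We have
\begin{equation}
  \det_{c,d=1}^m\left(\frac1{\sin(\beta_d-\alpha_c)}\right)\Big\langle\prod_{c=1}^m\Lambda_I(\alpha_c,\beta_c)\Big\rangle
  =\det_{c,d=1}^m\left(\frac{\langle\Lambda_I(\alpha_c,\beta_d)\rangle}{\sin(\beta_d-\alpha_c)}\right).
\end{equation}
\end{lemma}
\begin{proof}
Up to a factor independent of $I$, the weight $\varpi_I$ equals $\prod_{i\in I,j\in J}(\sin(u_i-u_j)[u_j-u_i])^{-1}$. We extend this product to all $j\neq i$. By \eqref{eqn:Trig}, the compensating factor is a constant multiple of
\[
  \prod_{i<i'\text{ in }I}\sin(u_i-u_{i'})\sin3(u_i-u_{i'}).
\]
This is, up to one-site factors, the product of the Vandermonde determinant $V_I$ of the $z_i$ and that of the $z_i^3$. Hence, $\varpi_I/Z_L^2=V_I\det_{i\in I,\,0\leqslant b<n}(g_iz_i^{3b})$ for some numbers $g_i$.

Let $A_c=\ee^{2\i\alpha_c}$ and $B_d=\ee^{2\i\beta_d}$. The Cauchy-Vandermonde determinant gives
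\begin{equation}
  \det\begin{pmatrix}z_i^{j}&(B_d-z_i)^{-1}\\ A_c^{j}&(B_d-A_c)^{-1}\end{pmatrix}
  =V_I\,\det_{c,d=1}^m\left(\frac1{B_d-A_c}\right)\prod_{c=1}^m\prod_{i\in I}\frac{A_c-z_i}{B_c-z_i},
\end{equation}
where $i\in I$ and $0\leqslant j<n$. We multiply by $\det(g_iz_i^{3b})$ and sum over $I$. By the Cauchy-Binet formula, the left-hand side becomes a single block determinant. Its upper-left block has determinant $\langle1\rangle=1$. The entry $(c,d)$ of the Schur complement of this block depends only on $A_c$ and $B_d$, and so it is given by the case $m=1$. Passing back to sines only rescales rows and columns, in the same way on both sides.
\end{proof}

\begin{theorem}
\label{thm:Finite}
We have
\begin{equation}
  \frac{\Omega_{m,L}(u)}{Z_L(u)^2}=\sum_{\epsilon\in\{\pm1\}^m}\ee^{\i\theta(\epsilon_1+\dots+\epsilon_m)}\,C_\epsilon\,\det_{c,d=1}^mK_{cd},
\end{equation}
where
\begin{equation}
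  \label{eqn:DefK}
  K_{cd}=\frac{[0]}{[v_d-v_c]}\,\frac{Z_{L+2}(u,v_c+\frac\pi6,v_d-\frac\pi6)}{Z_{L+2}(u,v_d+\frac\pi6,v_d-\frac\pi6)} .
\end{equation}
\end{theorem}
\begin{proof}
We apply Lemma \ref{lem:Wick} to \eqref{eqn:Expansion}, with $\alpha_c=v_c-\frac\pi6$ and $\beta_c=v_c+\frac\pi6$, and evaluate the entries by Proposition \ref{prop:TwoCharacters}. By \eqref{eqn:Reduction}, the character in the denominator of \eqref{eqn:DefK} equals $Z_L\prod_j\cos(v_d-u_j)$. Finally, Cauchy's formula gives $\det([0]/[v_d-v_c])=\prod_{c<d}\gamma(v_c-v_d)^{-1}$.
\end{proof}

\section{The infinite-volume limit}
\label{sec:Limit}

We relate the overlap to percolation on a cylinder in Section \ref{sec:Cylinder}. In Section \ref{sec:Asymptotics}, we find the behaviour of the character when most of its arguments vanish. We combine the two in Section \ref{sec:Proof}.

\subsection{The cylinder}
\label{sec:Cylinder}

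The reflection $(r,s)\mapsto(s,r)$ preserves the law of the loops, and $F_m(\lambda,\dots,\lambda)=F_m(0,\dots,0)$. We may therefore assume that $s\geqslant1$. For even $L>m$, we set
\begin{equation}
  u^\ast=(\underbrace{0,\dots,0}_r,\underbrace{-\lambda,\dots,-\lambda}_s,\underbrace{0,\dots,0}_{L-m}).
\end{equation}

\begin{proposition}
\label{prop:Cylinder}
We have $Z_L(u^\ast)\neq0$ and $\mathcal G_{r,s}(w)=\lim_{L\to\infty}\Omega_{m,L}(u^\ast)/Z_L(u^\ast)^2$.
\end{proposition}
\begin{proof}
Consider the loop model on the cylinder obtained by identifying faces that differ by $(L-s,s)$. Starting from the face $(0,0)$, take $r$ steps east, $s$ steps north and $L-m$ steps east. This closed path is the \textit{cut}. The $L$ medial edges that it crosses are our sites. We attach the parameter $0$ to each east step and $-\lambda$ to each north step, and we do the same for any other cut made of such steps.

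Replacing two consecutive steps (east, north) by (north, east) adds one medial vertex to the part below the cut. On the link pattern of this part, the vertex acts by $(1-p)+pe_i=\check R_i(\lambda)$. By \eqref{eqn:Exchange} and the rotation property, it maps the vector $\Psi$ of the old cut to that of the new one.

Both kinds of steps are present, so any translate of the cut to the south can be moved back to the cut in this way. We close off such a translate with a pattern $\pi$, weighted by $\Psi_\pi$. The pattern seen at our cut then has the weights $\Psi(u^\ast)$.

If an open circuit winds around the cylinder between the two cuts, then the pattern at our cut does not depend on $\pi$, because loops do not cross open edges. The probability of such a circuit tends to $1$ as the translate recedes. Hence, $\Psi(u^\ast)$ equals $Z_L(u^\ast)$ times the law of the link pattern below the cut. The component \eqref{eqn:Nested} is non-zero at $u^\ast$, and thus $Z_L(u^\ast)\neq0$.

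Above the cut, the same operator replaces (north, east) by (east, north). The pattern there has the law $\Psi(-u^\ast)/Z_L(u^\ast)$, and it is independent of the pattern below. Therefore, $\Omega_{m,L}(u^\ast)/Z_L(u^\ast)^2$ is the generating function of the number of loops on the cylinder that cross the first $m$ steps an odd number of times.

In the plane, this number is $\mathcal N$. The loops that cross these steps are almost surely finite. With probability tending to $1$, they lie in a box that embeds in the cylinder. Since both numbers are at most $m$, the generating functions converge.
\end{proof}

\subsection{The character}
\label{sec:Asymptotics}

The next lemma is a result of the type obtained by Gorin and Panova \cite{GP}. We need it uniformly in a complex domain, and give a direct proof.

\begin{lemma}
\label{lem:Asymptotics}
There is a complex neighbourhood $U$ of $[-\frac\pi3,\frac\pi3]$ with the following property. For all large odd $N$, there is a holomorphic function $q_N$ without zeros on $U$ such that, for each fixed odd $k$,
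\begin{equation}
  Z_{N+k}(t_1,\dots,t_k,0,\dots,0)=c_{N,k}\prod_{i=1}^kq_N(t_i)\left(\prod_{i<j}\frac{\sin\frac32(t_i-t_j)}{\sin(t_i-t_j)}+o(1)\right)
\end{equation}
as $N\to\infty$, locally uniformly on $U^k$. Here, $c_{N,k}$ is a non-zero constant.
\end{lemma}
\begin{proof}
Write $N=2\nu+1$. For $b=1,2$, we define
\begin{equation}
  \phi_b(t)=\int_{-t}^{t}(\cos3\xi-\cos3t)^\nu\cos(b\xi)\,\diff\xi .
\end{equation}

\noindent\textit{Step 1:} The substitution $\xi=t\eta$ gives
\begin{equation}
  \phi_b(t)=t(1-\cos3t)^\nu\int_{-1}^1\big(1-\eta^2g(t,\eta)\big)^\nu\cos(bt\eta)\,\diff\eta,\qquad
  g(t,\eta)=\frac{\sin^2(3t\eta/2)}{\eta^2\sin^2(3t/2)} .
\end{equation}
For real $|t|\leqslant\frac\pi3$, we have $g\geqslant1$ and $\eta^2g\leqslant1$. By continuity, $\mathrm{Re}\,g\geqslant\frac34$ and $\eta^2|g|^2\leqslant\frac32\mathrm{Re}\,g$ for $t$ in a small neighbourhood $U$. This implies $|1-\eta^2g|^2\leqslant1-\frac38\eta^2$. After rescaling $\eta$ by $\nu^{-1/2}$, dominated convergence shows that $\sqrt\nu$ times the last integral tends to $\sqrt{\pi/g(t,0)}\neq0$, uniformly on $U$. Thus $\phi_2/\phi_1\to1$ uniformly, and $q_N(t)=\phi_1(t)/\sin^Nt$ has no zeros in $U$ for large $N$.

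\medskip\noindent\textit{Step 2:} Expanding the power in the definition of $\phi_b$ shows that it is a combination of the functions $\ee^{\i(3j\pm b)t}$ with $j=-\nu,2-\nu,\dots,\nu$. For $1\leqslant j\leqslant k$, we set
\begin{equation}
  \chi_j(t)=\ee^{3\i(j-(k+1)/2)t}\times\begin{cases}\phi_1(t),&j\text{ odd},\\ \phi_2(t),&j\text{ even}.\end{cases}
\end{equation}
Since $3j\pm2=3(j\pm1)\mp1$, these functions lie in the span of the $N+k$ exponentials in \eqref{eqn:DefZ}. They vanish to order $N$ at $t=0$. By Step 1,
\begin{equation}
  \label{eqn:ChiLimit}
  \frac{\det_{i,j=1}^k\chi_j(t_i)}{\prod_{i=1}^k\phi_1(t_i)}\longrightarrow\det_{i,j=1}^k\ee^{3\i(j-(k+1)/2)t_i}=\prod_{i<j}2\i\sin\tfrac32(t_j-t_i),
\end{equation}
and so they are linearly independent for large $N$.

We complete them to a basis of the span and let $N$ arguments of \eqref{eqn:DefZ} tend to $0$. The derivatives of order less than $N$ at $0$ are independent functionals on the span, and they annihilate the $\chi_j$. The confluent determinant is therefore block triangular, and $Z_{N+k}$ is a non-zero constant times
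\[
  \frac{\det_{i,j=1}^k\chi_j(t_i)}{\prod_i\sin^Nt_i\,\prod_{i<j}\sin(t_i-t_j)} .
\]
Both sides of \eqref{eqn:ChiLimit} vanish at $t_i=t_j$. Division by $\prod_{i<j}\sin(t_i-t_j)$ thus preserves holomorphy and, by Cauchy's formula, locally uniform convergence.
\end{proof}

\subsection{The two-point function}
\label{sec:Proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
We set $u_{m+1}=\dots=u_L=0$ and let $(u_1,\dots,u_m)$ vary in a small closed polydisc $D$ centred at $(u^\ast_1,\dots,u^\ast_m)$. We choose its radii distinct, so that the $u_c$ are distinct on the distinguished boundary of $D$. Write $L=N+k$, where $k\in\{m,m+1\}$ is odd.

First, we move all arguments of the characters into $U$. Define
\[
  H(\alpha,\beta)=\sin(\alpha-\beta)\,Z_{L+2}(u,\alpha,\beta).
\]
Then
\begin{equation}
  \label{eqn:KH}
  K_{cd}=\frac{3}{4[v_c-v_d][v_d-v_c]}\,\frac{H(\alpha_c,\beta_d)}{H(\alpha_d,\beta_d)},\qquad\alpha_c=v_c+\frac\pi6,\quad\beta_d=v_d-\frac\pi6 .
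\end{equation}
Here, $\alpha_c$ is $u_c$ or $u_c+\frac\pi3$, and $\beta_d$ is $u_d$ or $u_d-\frac\pi3$. Only the last value may lie outside $U$. By \eqref{eqn:Reduction}, the two functions $H(\alpha,u_d\pm\frac\pi3)$ are non-zero multiples of
\[
  [\alpha-u_d][u_d-\alpha]\,Z_L(u_1,\dots,\widehat{u_d},\dots,u_L,\alpha),
\]
with factors independent of $\alpha$. The hat marks an omitted argument. We may therefore replace $\beta_d=u_d-\frac\pi3$ by $u_d+\frac\pi3$ in \eqref{eqn:KH}.

All arguments now lie near the interval $[-\lambda,\frac\pi3]$, whose length is less than $\frac{2\pi}3$. The factors $\sin\frac32(t_i-t_j)/\sin(t_i-t_j)$ have no zeros there.

Second, we apply Lemma \ref{lem:Asymptotics} with $k+2$ variables. It gives
\begin{equation}
  \frac{H(\alpha_c,\beta_d)}{H(\alpha_d,\beta_d)}=\frac{\rho_N(\alpha_c)}{\rho_N(\alpha_d)}\left(\frac{\sin\frac32(\alpha_c-\beta_d)}{\sin\frac32(\alpha_d-\beta_d)}+o(1)\right),\qquad
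  \rho_N(\alpha)=q_N(\alpha)\prod_{j=1}^k\frac{\sin\frac32(\alpha-u_j)}{\sin(\alpha-u_j)} .
\end{equation}
The ratio of sines is not affected by the shift of $\beta_d$ by $\frac{2\pi}3$, and it equals $\cos\frac32(v_c-v_d)$. The factors $\rho_N$ conjugate $K$ by a diagonal matrix and drop out of the determinant. By \eqref{eqn:Trig}, we obtain $\det K_{cd}\to\det\kappa(v_c-v_d)$.

The denominators in \eqref{eqn:KH} and in $C_\epsilon$ vanish on $D$ only if two of the $u_c$ coincide. By Theorem \ref{thm:Finite}, $\Omega_{m,L}/Z_L^2$ tends to $F_m$ uniformly on the compact subsets of $D$ on which the $u_c$ are distinct.

Third, Lemma \ref{lem:Asymptotics} with $k$ variables shows that $Z_L$ has no zeros on $D$ for large $L$. Hence, $\Omega_{m,L}/Z_L^2$ is holomorphic there. It converges uniformly on the distinguished boundary, and thus on all of $D$ by the maximum principle. It follows that $F_m$ is holomorphic at the centre of $D$. By Proposition \ref{prop:Cylinder}, its value there is $\mathcal G_{r,s}(w)$. Shifting all arguments by $\lambda$ completes the proof.
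\end{proof}

\section{The homogeneous limit}
\label{sec:Homogeneous}

We now evaluate $F_m$ at coinciding arguments. We first write its value as a multiple residue, and then prove Theorem \ref{thm:Diagonal}.

\subsection{A multiple contour-integral formula}

Let $T_k(u)=C_\epsilon\det\kappa(v_c-v_d)$ for the sign vector $\epsilon$ whose first $k$ entries are $+1$ and whose other entries are $-1$.

\begin{proposition}
\label{prop:Residue}
We have
\begin{equation}
  \mathcal G_{r,s}(2\cos\theta)=\sum_{k=0}^m\frac{\ee^{\i(2k-m)\theta}}{k!\,(m-k)!}\oint\frac{\diff u_1}{2\pi\i}\cdots\oint\frac{\diff u_m}{2\pi\i}\;\frac{T_k(u)\prod_{c\neq d}(u_c-u_d)}{\prod_{c=1}^m(u_c-\lambda)^r\,u_c^{\,s}},
\end{equation}
where each contour consists of two small circles around $0$ and $\lambda$.
\end{proposition}
\begin{proof}
Any symmetric holomorphic function $f$ satisfies
\[
  f(x_1,\dots,x_m)=\frac1{m!}\oint\frac{\diff u_1}{2\pi\i}\cdots\oint\frac{\diff u_m}{2\pi\i}\;\frac{f(u)\prod_{c\neq d}(u_c-u_d)}{\prod_{c,d}(u_c-x_d)} .
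\]
For distinct $x_c$, this is the residue theorem, and the general case follows by continuity. We take $f=F_m$. Each term of \eqref{eqn:DefF} becomes holomorphic inside the contours after multiplication by $\prod_{c\neq d}(u_c-u_d)$. The $\binom mk$ terms with $k$ positive signs have equal integrals.
\end{proof}

\subsection{The diagonal}

\begin{proof}[Proof of Theorem \ref{thm:Diagonal}]
Let $\omega=\ee^{2\pi\i/3}$. We introduce coordinates $y_c$ through
\[
  \ee^{\i u_c}=\frac{1+\omega y_c}{1+\bar\omega y_c},
\]
and set $\mathsf n_c=1-y_c+y_c^2$. For a pair $c,d$ with $u=u_c-u_d$, we abbreviate
\begin{equation}
  \mathsf q=y_c-y_d,\qquad\mathsf p=1-y_d+y_cy_d,\qquad\mathsf d=2\mathsf p-\mathsf q=2-y_c-y_d+2y_cy_d,\qquad\mathsf n=\mathsf n_c\mathsf n_d .
\end{equation}
Then $\sqrt{\mathsf n}\,\ee^{\i u/2}=\mathsf p+\omega\mathsf q$, and therefore
\begin{equation}
  \big(\sin u,\,[u],\,[-u]\big)=\frac{\sqrt3}{2\mathsf n}\big(\mathsf q\mathsf d,\ \mathsf p^2-\mathsf q^2,\ \mathsf p(\mathsf p-2\mathsf q)\big),\qquad
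  \cos\frac{3u}2=\frac{\mathsf d(\mathsf p+\mathsf q)(\mathsf p-2\mathsf q)}{2\,\mathsf n^{3/2}} .
\end{equation}
Let $\mathcal R$ be the ring obtained from $\mathbb Z[y_1,\dots,y_m]$ by inverting the polynomials with constant term $\pm1$. We write $\ast$ for an unspecified unit of $\mathcal R$. The factors that occur in \eqref{eqn:DefF} are
\begin{align}
  \gamma(u)&=\frac{\ast}{\mathsf q^2\mathsf d^2},&
  \gamma(u)\gamma\big(u\pm\tfrac\pi3\big)&=\mp\frac{[\mp u]^2}{[\pm u]\sin u}=\frac{\ast}{\mathsf q\mathsf d},\label{eqn:GammaY}\\
  \kappa(u)&=\frac{\sqrt{\mathsf n}}2\left(\frac1{\mathsf p}+\frac1{\mathsf p-\mathsf q}\right),&
  \kappa\big(u\pm\tfrac\pi3\big)&=\frac{3[\pm u]}{2\cos(3u/2)}=\frac{\sqrt{\mathsf n}}2\,\frac{3\sqrt3\,\ast}{\mathsf d}.\label{eqn:KappaY}
\end{align}

First, we bound the denominators. The factors $\sqrt{\mathsf n}/2$ come out of each determinant as $2^{-m}\prod_c\mathsf n_c$. Each permutation in its expansion uses an even number of entries with $\epsilon_c\neq\epsilon_d$, and so $\sqrt3$ appears to an even power. Hence, the coefficient of each power of $\ee^{\i\theta}$ in $2^mF_m\prod_{c<d}\mathsf q^2\mathsf d^3$ lies in $\mathcal R$.

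Second, we lower the exponents. By Theorem \ref{thm:Main}, $F_m$ has no pole along $\mathsf q=0$. We claim that its pole along $\mathsf d=0$, where $u=\pi$ modulo $2\pi$, is at most double.

A triple pole can only come from a term with $\epsilon_c\neq\epsilon_d$, through the product of the entries $(c,d)$ and $(d,c)$ with the complementary minor. We pair this term with the one in which $\epsilon_c$ and $\epsilon_d$ are exchanged. The complementary minors coincide. Since $\gamma$ has period $\pi$, the factors of $C_\epsilon$ that involve a third index also have equal products at $u=\pi$. The remaining factors are
\[
  \gamma(u)\,\gamma\big(u\pm\tfrac\pi3\big)\,\kappa\big(u\pm\tfrac\pi3\big)^2=\mp\frac{9\,[\mp u]\,[u][-u]}{4\sin u\,\cos^2(3u/2)} .
\]
Their leading poles cancel because $[\pi]=[-\pi]$. This proves the claim.

The polynomials $\mathsf q$ and $\mathsf d$ are primitive and irreducible. By Gauss's lemma, the coefficients of $2^mF_m\prod_{c<d}\mathsf d^2$ thus lie in $\mathcal R$. At $y=0$, the elements of $\mathcal R$ take integer values and $\mathsf d=2$. Hence, $2^{m^2}\mathcal G_{0,m}$ has integer coefficients as a Laurent polynomial in $\ee^{\i\theta}$, and so also as a polynomial in $w$.

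Finally, the coefficient of $w^m$ comes from the term $\epsilon=(1,\dots,1)$. With $\bar y=y/(y-1)$, we have
\begin{equation}
  \frac1{\mathsf p}+\frac1{\mathsf p-\mathsf q}=\frac1{1-y_d}\left(\frac1{1-y_c\bar y_d}+\frac1{1-y_c-\bar y_d}\right)
  =\frac1{1-y_d}\sum_{i,j\geqslant0}\left(\delta_{ij}+\binom{i+j}i\right)y_c^{\,i}\,\bar y_d^{\,j}.
\end{equation}
As $y\to0$, the determinant of $\kappa(u_c-u_d)$ is therefore asymptotic to $2^{-m}\prod_{c<d}(-\mathsf q^2)$ times \eqref{eqn:Pascal}. Moreover, $\gamma(u)\sim-1/(4\mathsf q^2)$. The term thus tends to $2^{-m^2}$ times \eqref{eqn:Pascal}.
\end{proof}

We list the first cases. The polynomial $\mathcal G_{0,m}$ has the parity of $m$ and equals $1$ at $w=1$. For $m\leqslant3$, it is thus fixed by \eqref{eqn:Pascal}. For $m=4$, one more coefficient is needed. Evaluating the coefficient of $\ee^{2\i\theta}$ in Proposition \ref{prop:Residue} gives $26621/2^{16}$. We find
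\begin{equation}
  \mathcal G_{0,2}=\frac{11+5w^2}{2^4},\qquad
  \mathcal G_{0,3}=\frac{492w+20w^3}{2^9},\qquad
  \mathcal G_{0,4}=\frac{39311+26093w^2+132w^4}{2^{16}} .
\end{equation}
In particular, $\tau_p(2,2)=39311/65536$.

\section{Conclusion}
\label{sec:Conclusion}

We have obtained a closed expression for the two-point function of critical bond percolation on the square lattice, for every separation and every anisotropy. It is the constant term of the generating function of the number of separating loops, which we have computed both on cylinders and in the plane. The integrable input consists of the exchange and rotation relations, one factorised component and the sum rule of the polynomial solution.

Several questions remain open. First, the formula has $2^m$ terms, which cancel to a large extent. We have not been able to extract from it the expected decay $\tau_{1/2}(x)\sim A|x|^{-5/24}$, and an asymptotic analysis that determines $A$ would be of great interest. Second, $F_m$ is defined for arbitrary angles. We expect it to give the two-point function on other isoradial graphs, in terms of the tracks that separate the two points, in the spirit of \cite{Kenyon}. Our proof covers only the square lattice. Third, Theorem \ref{thm:Diagonal} suggests that the law of $\mathcal N$ on the diagonal is that of a natural statistic on a set of $2^{m^2}$ objects. We do not know such a description.

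\begin{thebibliography}{99}

\bibitem{KO} B.~Kaufman and L.~Onsager, Crystal statistics III. Short-range order in a binary Ising lattice, Phys. Rev. 76 (1949) 1244.

\bibitem{MPW} E.~W.~Montroll, R.~B.~Potts and J.~C.~Ward, Correlations and spontaneous magnetization of the two-dimensional Ising model, J. Math. Phys. 4 (1963) 308.

\bibitem{Kenyon} R.~Kenyon, The Laplacian and Dirac operators on critical planar graphs, Invent. Math. 150 (2002) 409.

\bibitem{BKW} R.~J.~Baxter, S.~B.~Kelland and F.~Y.~Wu, Equivalence of the Potts model or Whitney polynomial with an ice-type model, J. Phys. A 9 (1976) 397.

\bibitem{Grimmett} G.~Grimmett, \textit{Percolation}, second edition, Springer (1999).

\bibitem{MN} S.~Mitra and B.~Nienhuis, Exact conjectured expressions for correlations in the dense O(1) loop model on cylinders, J. Stat. Mech. (2004) P10006, arXiv:cond-mat/0407578.

\bibitem{HBZD} H.~Hu, H.~W.~J.~Bl\"ote, R.~M.~Ziff and Y.~Deng, Short-range correlations in percolation at criticality, Phys. Rev. E 90 (2014) 042106.

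\bibitem{IP} Y.~Ikhlef and A.~Ponsaing, Finite-size left-passage probability in percolation, arXiv:1202.5476.

\bibitem{Zhou} W.~Zhou, An exact strip observable and the half-plane one-arm probability for critical bond percolation on the square lattice, arXiv:2609.18421.

\bibitem{Romik} D.~Romik, Connectivity patterns in loop percolation I: the rationality phenomenon and constant term identities, arXiv:1303.6341.

\bibitem{ABC} M.~Akyazi-Zavadski, N.~Berestycki and S.~Chhita, On Romik's rationality conjectures for critical percolation, arXiv:2611.26570.

\bibitem{KMST} N.~Kitanine, J.~M.~Maillet, N.~A.~Slavnov and V.~Terras, Exact results for the $\sigma^z$ two-point function of the XXZ chain at $\Delta=1/2$, arXiv:hep-th/0506114.

\bibitem{Cantini} L.~Cantini, Finite size emptiness formation probability of the XXZ spin chain at $\Delta=-1/2$, J. Phys. A 45 (2012) 135207.

\bibitem{HP} C.~Hagendorf and G.~Parez, On the logarithmic bipartite fidelity of the open XXZ spin chain at $\Delta=-1/2$, arXiv:2111.15223.

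\bibitem{Andrews} G.~E.~Andrews, Plane partitions (III): the weak Macdonald conjecture, Invent. Math. 53 (1979) 193.

\bibitem{DFZJ} P.~Di~Francesco and P.~Zinn-Justin, Around the Razumov--Stroganov conjecture: proof of a multi-parameter sum rule, Electron. J. Combin. 12 (2005) R6.

\bibitem{MS} J.~M.~Maillet and J.~Sanchez de Santos, Drinfel'd twists and algebraic Bethe ansatz, arXiv:q-alg/9612012.

\bibitem{BOS} A.~Borodin, G.~Olshanski and E.~Strahov, Giambelli compatible point processes, Adv. Appl. Math. 37 (2006) 209.

\bibitem{GP} V.~Gorin and G.~Panova, Asymptotics of symmetric polynomials with applications to statistical mechanics and representation theory, Ann. Probab. 43 (2015) 3052.

\end{thebibliography}

\end{document}
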